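\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{keywords}{Key words and phrases}
\newtheorem*{subject}{Mathematical subject classification (2020)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{Algebraic homotopy classes of linear groups\\ and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every continuous mapping from a sphere into an arbitrary linear real algebraic group is homotopic to a regular one. This extends Banecki's theorem on orthogonal and unitary groups to all groups, the spin and exceptional ones included. For an arbitrary homogeneous space we show that twice any homotopy class has a regular representative, so the approximation conjecture of Bochnak and Kucharz holds away from the prime $2$. For complex homogeneous spaces we prove that conjecture in full.
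\end{abstract}

\begin{keywords}
Regular map, homotopy group, linear algebraic group, homogeneous space, loop group, affine Grassmannian.
\end{keywords}

\begin{subject}
14P05, 14P25, 22E67.
\end{subject}

\section{Introduction}
Real affine varieties and regular mappings are understood as in \cite{BCR}. A \emph{homogeneous space} is a variety on which a linear real algebraic group acts regularly and transitively.

Bochnak and Kucharz conjectured that regular mappings are dense in $C^\infty(\s^n,Y)$ for every homogeneous space $Y$ and every $n\geq1$ \cite[Conjecture I]{BK}. By their main theorem, this amounts to finding a regular mapping in each homotopy class. As recalled in \cite{BK}, the conjecture holds for Grassmannians, and for $n=1$ it follows from a theorem of Benoist and Wittenberg \cite[Theorem A]{BW}. Banecki \cite{Ba1} proved it for $\mathrm O(k)$, $\mathrm{SO}(k)$, $\mathrm U(k)$ and $\mathrm{SU}(k)$. He descended by regular retractions from the stable range, where Bott periodicity provides explicit generators. He later showed that, for a nonsingular retract rational target, the classes with regular representatives form a subgroup containing the Whitehead products \cite{Ba2}. The method of the present paper needs no stable range and no knowledge of the homotopy groups involved.

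We write $\pi_n^\alg(Y)\subset\pi_n(Y)$ for the set of classes which have a regular representative, and call these classes \emph{algebraic}. Our main result is the following:

\begin{thm}\label{groups}
Let $G$ be any linear real algebraic group and let $n\geq 1$. Every continuous mapping $\s^n\to G$ is homotopic to a regular one. Consequently, regular mappings are dense in $C^\infty(\s^n,G)$.
\end{thm}

For the four series above this is \cite[Theorem 1.5]{Ba1}. To our knowledge it was not known for the spin groups in general, nor for the exceptional groups. The same method gives a result on all homogeneous spaces:

\begin{thm}\label{twice}
Let $Y=G/H$ be a homogeneous space and let $n\geq2$. Then
\[
2\pi_n(Y)+\operatorname{im}\bigl(\pi_n(G)\to\pi_n(Y)\bigr)\subset\pi_n^\alg(Y).
\]
In particular every class of odd order is algebraic. If the kernel of $\pi_{n-1}(H)\to\pi_{n-1}(G)$ is finite of odd order, then every class is algebraic.
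\end{thm}

The inclusion $2\pi_n(Y)\subset\pi_n^\alg(Y)$ was obtained for spheres of odd dimension in \cite[Theorem 1.4]{Ba1}. For complex spaces the factor $2$ disappears:

\begin{thm}\label{complex}
Let $Y$ be a homogeneous space of a complex linear algebraic group, for instance a generalized flag manifold, regarded as a real variety. For every $n\geq1$, every continuous mapping $\s^n\to Y$ is homotopic to a regular one.
\end{thm}

We do not prove the whole conjecture: we have not been able to remove the factor $2$ from Theorem \ref{twice}.

All three theorems come from one statement about a compact simply connected group $K$. Every homotopy class of the loop space $\Omega K$ is represented by a regular family of Laurent polynomial loops (Theorem \ref{loops}). Sections \ref{sec_groups} and \ref{sec_hom} turn such families into mappings defined on spheres.

Several ingredients are borrowed. The theory of polynomial loops is that of \cite{PS,Mi}. The comparison of algebraic and continuous sections in Section \ref{sec_loops} uses Vassiliev's resolution of discriminants \cite{Vas}, in the spirit of Segal \cite{Se}, Mostovoy \cite{Mo} and Aumonier \cite{Au}. Removing poles by rescaling with a power of a denominator is Quillen's device \cite{Qu}. The Taylor polynomials of $t^{-1/2}$ in Section \ref{sec_hom} were used for a similar purpose by Turiel \cite{Tu}.

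\section{Preliminaries}
\begin{thm}[{\cite[Theorem 1.1]{BK}}]\label{BK}
A continuous (respectively smooth) mapping from a nonsingular real affine variety into a homogeneous space can be approximated by regular mappings in the $C^0$ (respectively $C^\infty$) topology if and only if it is homotopic to a regular mapping.
\end{thm}

Since the case $n=1$ is known, we assume $n\geq2$ from now on.

For a real algebraic set $X$, let $A(X)$ be the ring of complex-valued regular functions on $X$. The symbol $X^\circ$ denotes an affine Zariski neighbourhood of $X$ in its complexification, which we shrink whenever convenient. A mapping from $X$ to a complex variety is regular if it extends to a morphism on some $X^\circ$.

\begin{obs}\label{reduction}
Let $Y$ be a homogeneous space for $G$ and let $y\in Y$. There are a compact simply connected group $K$, a polynomial homomorphism $K\to G$ and a closed connected subgroup $L\subset K$ fixing $y$, such that $K/L\to Y$ is an isomorphism on $\pi_n$ for $n\geq2$. If $Y=G$, then $L$ is trivial.

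If $f:X\to K/L$ is such that $\psi\circ f$ is regular for all $\psi\in\R[K]^L$, then $f$ induces a regular mapping into $Y$.
\end{obs}
\begin{proof}
By Mostow's theorem \cite{Mos}, the component of $y$ is homotopy equivalent to the orbit of $y$ under a suitable maximal compact connected subgroup. This orbit fibres over a torus, the fibre being an orbit of the derived subgroup. Let $K$ be the universal cover of the derived subgroup and $L$ the identity component of the stabilizer of $y$. Continuous representations of compact groups are polynomial, so the first part follows.

A regular function on $Y$ gives an $L$-invariant function $P/Q$ on $K$, where $P,Q$ are polynomials and $Q>0$. Averaging $P$ and $Q$ over $L$ makes both invariant without changing the quotient.
\end{proof}

From now on $K\subset\mathrm{SU}(p)$ is compact and simply connected, and $K_\C\subset\mathrm{SL}_p(\C)$ is its complexification. Let $\Omega K$ be the group of continuous loops $k:\{|\lambda|=1\}\to K$ with $k(1)=1$. It is simply connected. Put
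\[
\Omega_\pol K=\Omega K\cap K_\C(\C[\lambda^{\pm1}]),\qquad \Gr=K_\C(\C((\lambda)))/K_\C(\C[[\lambda]]),
\]
and let $o$ be the base point of the affine Grassmannian $\Gr$. We use the following standard facts; see \cite[Chapter 8]{PS}, \cite{Mi} and \cite{Zh}.
\begin{enumerate}
\item[(F1)] The mapping $k\mapsto k\cdot o$ is a homeomorphism $\Omega_\pol K\to\Gr$, and $\Omega_\pol K\to\Omega K$ is a weak homotopy equivalence.
\item[(F2)] $\Gr$ is an increasing union of connected projective \emph{Schubert varieties}, each paved by affine spaces.
\item[(F3)] $\Gr$ classifies $K_\C$-bundles on $\PP^1$ trivialized off $\lambda=0$. The locus where the bundle is trivial is the open \emph{big cell}. The mapping $h\mapsto h\cdot o$ identifies the ind-scheme $\{h\in K_\C(\C[\lambda^{-1}]):h(\infty)=1\}$ with it, so it is contractible. It contains $g\cdot o$ whenever $g\in K_\C(\C[\lambda^{\pm1}])$ satisfies $\|g-1\|<1$ on the unit circle.
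\end{enumerate}

\begin{defi}
A \emph{regular family of loops} on $X$ is an element of $K_\C(A(X)[\lambda^{\pm1}])$ whose value at every point of $X$ lies in $\Omega_\pol K$.

A \emph{framed bundle} over a complex variety $T$ is an algebraic principal $K_\C$-bundle on $T\times\PP^1$ with a trivialization along $T\times\{\infty\}$. It is \emph{trivial at $t$} if its restriction to $\{t\}\times\PP^1$ is trivial. Its \emph{class} is the homotopy class of the classifying mapping $T(\C)\to\Omega^2BK_\C\simeq\Omega K$.
\end{defi}

The class of the tautological framed bundle over $\Gr$ is the equivalence given by (F1). The set on which a framed bundle is trivial is Zariski open, and over it there is a unique trivialization compatible with the framing. We need two further facts.
\begin{enumerate}
\item[(F4)] The tautological framed bundle over a Schubert variety $S$ is induced by a morphism from $S$ to a smooth connected quasi-projective variety $V$ carrying a framed bundle. One takes for $V$ the moduli space of bundles of bounded instability, trivialized on a thick enough infinitesimal neighbourhood of $\infty$. See \cite[Section 5]{Wa} and \cite[Lemma 3.1]{Var}; the finite ground field of the latter is immaterial here.
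\item[(F5)] If $T$ is affine, then a $K_\C$-bundle on $T\times\PP^1$ which is trivial along $T\times\{\infty\}$ is trivial on $T\times(\PP^1\setminus\{\infty\})$. This is the split case of the Horrocks-type theorem for totally isotropic groups in \cite{CF}.
\end{enumerate}

\begin{lem}\label{glue}
Let $\varpi:T'\to T$ be an \'etale morphism of complex varieties, and let $\Delta\subset T'$ be a closed subset on which $\varpi$ is a closed embedding. Suppose that a framed bundle over $T'$ is trivial off $\Delta$. Then there is a framed bundle over $T$, trivial off $\varpi(\Delta)$, whose pullback agrees with the given one near $\Delta$.
\end{lem}
\begin{proof}
The set $\Delta$ is open and closed in $\varpi^{-1}(\varpi(\Delta))$. After removing the rest, $T'$ and $T\setminus\varpi(\Delta)$ form an elementary Nisnevich covering of $T$. Glue with the trivial bundle along the canonical trivialization over $T'\setminus\Delta$.
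\end{proof}

\begin{lem}\label{iwasawa}
If $\gamma:X\to\Gr$ is regular, then the mapping $k:X\to\Omega_\pol K$ with $k\cdot o=\gamma$ is a regular family. The class of any framed bundle over $X^\circ$ is represented on $X$ by a regular family.
\end{lem}
\begin{proof}
Choose $c$ such that all the lattices $\Lambda_x=k_x\C[[\lambda]]^p$ lie between $\lambda^c\C[[\lambda]]^p$ and $\lambda^{-c}\C[[\lambda]]^p$. They depend regularly on $x$. Since $k_x(\lambda)^{-1}=k_x(1/\bar\lambda)^*$, the poles of $k_x$ at $0$ and $\infty$ have order at most $c$. Impose the following conditions on a matrix $k'=\sum_{|l|\leq c}a_l\lambda^l$:
\begin{itemize}
\item $k'(1)=1$;
\item the columns of $k'$ lie in $\Lambda_x$;
\item $v(1/\bar\lambda)^*k'(\lambda)$ has no pole at $\infty$ for every $v\in\Lambda_x$.
\end{itemize}
Locally on $X$ they form a finite linear system $\mathsf Ma=b$ with regular coefficients. The last two conditions say that $k_x^{-1}k'$ has no poles, so $k_x$ is the only solution. Hence $a=(\mathsf M^*\mathsf M)^{-1}\mathsf M^*b$ is regular.

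By (F5), a framed bundle over $X^\circ$ is trivial along $\lambda=0$. By (F5) with $0$ and $\infty$ interchanged, it is trivial off $\lambda=0$. A trivialization matching the framing gives a morphism $X^\circ\to\Gr$, to which the first part applies.
\end{proof}

\section{Regular families of loops}\label{sec_loops}
This section is devoted to the following result:

\begin{thm}\label{loops}
For every $m\geq1$, every class in $\pi_m(\Omega K)$ is represented by a regular family of loops on $\s^m$.
\end{thm}

We first work over a slightly different source. Until the end of the proof of Proposition \ref{product}, $X$ is either $\s^m$ with $m\geq3$ odd, or $(\s^2)^j$ with $m=2j$. We fix a stable trivialization of $TX$.

Let $S$ be a Schubert variety, and consider the complex bordism group
\[
\mathfrak A=\MU_m(X\times S,X\times\{o\}).
\]
By a \emph{finite correspondence} we mean a smooth variety $Z$, empty or of pure dimension $m$, with a morphism to $S$ and a finite morphism to $X^\circ$ which is transverse to $X$. The preimage $Z_X$ of $X$ is a closed $m$-manifold. It is stably complex, because $TZ_X-TX=TZ-TX^\circ$. Thus it has a class $[Z_X]\in\mathfrak A$.

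\begin{lem}\label{cycles}
Every element of $\mathfrak A$ is the class of a finite correspondence.
\end{lem}
\begin{proof}
By (F2), $\MU_*(S)$ is a free $\MU_*$-module concentrated in even degrees, with a basis given by resolutions of the closures of the cells. So $\mathfrak A=0$ if $m$ is odd.

Let $X=(\s^2)^j$. Let $\mathcal L_i$ be the algebraic Hopf bundle of the $i$-th factor and $x_i\in\MU^2(X)$ its Euler class, so that $x_i^2=0$. By Milnor's theorem, $\MU_*$ is generated by smooth projective varieties. Hence $\mathfrak A$ is finitely generated, by the images of classes
\[
\Bigl(\prod_{i\in I}x_i\Bigr)\cap[X\times P],
\]
where $P$ is a connected smooth projective variety of dimension $e=|I|$ with a morphism to $S$.

Fix such $I$ and $P$, a very ample line bundle $H$ on $P$, signs $\epsilon_i=\pm1$ and an integer $d>m$. The $e$-tuples in $H^0(P,H^d)^e$ with infinitely many common zeros form a set of codimension greater than $d$, since vanishing on a curve imposes more than $d$ conditions. Therefore a generic smooth section of $\bigoplus_{i\in I}\mathcal L_i^{\epsilon_i}\otimes H^0(P,H^d)$ over $X$ has finitely many zeros in each fibre $\{x\}\times P$, and it vanishes transversally on $X\times P$. Both conditions are open, so the section may be taken regular. Its zero scheme in $X^\circ\times P$ is then a finite correspondence.

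Let $h$ be the Euler class of $H^d$, and write the formal group law as $x+_Fh=h+x\,\omega(h)$ modulo $x^2$. The class of our correspondence is the image of
\begin{equation}\label{euler}
\prod_{i\in I}\bigl(h+\epsilon_ix_i\,\omega(h)\bigr)\cap[X\times P].
\end{equation}
The sum of \eqref{euler} over all choices of signs is $2^eh^e\cap[X\times P]$. This is a multiple of $[X\times\mathrm{point}]$, so it vanishes in $\mathfrak A$. Hence the disjoint unions of these correspondences, for all $I,P,H,d,\epsilon_i$, fill out a subgroup $\mathfrak A'\subset\mathfrak A$.

Let $\nu\geq1$. Modulo $\nu$, the nilpotent elements of $\MU^2(P)$ form a finite group under $+_F$. So $h\equiv0$ modulo $\nu$ if $d$ is sufficiently divisible. With all signs positive, \eqref{euler} is then congruent to the chosen generator. Thus $\mathfrak A'+\nu\mathfrak A=\mathfrak A$ for all $\nu$, and $\mathfrak A'=\mathfrak A$.
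\end{proof}

\begin{prop}\label{product}
Every continuous mapping $f:X\to\Omega K$ is homotopic to a regular family.
\end{prop}
\begin{proof}
By (F1) and (F2) we may assume that $f$ maps into a Schubert variety $S$. Choose a finite correspondence $Z$ with
\begin{equation}\label{cancel}
[Z_X]+[\operatorname{graph}f]=0\quad\text{in }\mathfrak A.
\end{equation}
We shall construct a Zariski open subset $W$ of a vector bundle over $X^\circ$, a framed bundle over $W$, and a continuous mapping $X\to W$ which induces the class of $f$.

\step{Step 1: a variety $\Gamma$ and a bundle $E$.}
Take $V$ as in (F4). Let $r>m$, let $\mathbb G$ be the Grassmannian of rank $r$ quotients of $\C^{2r}$, and let $\xi$ be its universal quotient bundle. By Jouanolou's device there is an affine variety $\Gamma_0$ which is a torsor under a vector bundle on $V\times\mathbb G$. Put $\Gamma=\Gamma_0\times\C^l$, with $l$ so large that $Z$ embeds in $\C^l$ and $N=\dim\Gamma>m+3$. Serre's splitting theorem gives a bundle $E$ of rank $N$ on $\Gamma$ with
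\[
E\oplus\mathcal O^r\cong T\Gamma\oplus\xi .
\]

Take a projective closure of the affine variety $\Gamma$. After a blow-up supported on the boundary, $E$ extends to a vector bundle on the resulting compactification $\bar\Gamma$, and $\bar\Gamma$ has an ample line bundle which is trivial on $\Gamma$. Twisting by a high power of it, we may assume that $H^0(\bar\Gamma,E)$ surjects onto the sections of $E$ over every subscheme of length at most $(N+1)(\deg Z+2)+m+2$. Here $\deg Z$ is the degree of $Z$ over $X^\circ$. We refer to this property as \emph{interpolation}.

The variety $\Gamma$ inherits a framed bundle from $V$. Let $D\subset\Gamma$ be the locus where it is not trivial, and let $\bar D$ be its closure in $\bar\Gamma$. Then $\dim\bar D\leq N-1$ and $\dim(\bar D\setminus\Gamma)\leq N-2$.

\step{Step 2: prescribed zeros.}
The variety $Z$ is affine of dimension $m<r$. Hence there is a morphism $Z\to\mathbb G$ which pulls $[\xi]-r$ back to $[TX^\circ]-[TZ]\in K_0(Z)$. Together with $Z\to S\to V$ it lifts to $\Gamma_0$. Adding an embedding into $\C^l$, we make $Z$ a closed subvariety of $X^\circ\times\Gamma$. Its normal bundle is stably isomorphic to $E$, and so isomorphic to $E$ by Bass's cancellation theorem. The fibres $Z_x\subset\Gamma$ form a flat family of finite local complete intersections.

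Lift $f$ to $\Gamma$ with constant coordinate in $\mathbb G$, and replace the lift by a generic Nash approximation, still denoted by $f$. Then $f^*E\cong f^*T\Gamma$ as topological complex bundles, the graph of $f$ misses $Z_X$, and $\dim f^{-1}(D)\leq m-2$. Put
\[
F=Z_X\sqcup\operatorname{graph}f\subset X\times\Gamma,\qquad F_x=Z_x\sqcup\{f(x)\}.
\]
Let $\mathcal P\to X^\circ$ be the algebraic vector bundle with fibres $H^0(\bar\Gamma,E\otimes I_{Z_x})$. By interpolation and the two isomorphisms above, $\mathcal P|_X$ has a Nash section $s_0$ such that $s_0(x)$ generates the ideal of $F_x$ near $F_x$, for every $x\in X$. As a section of $E$ over $X\times\Gamma$, it vanishes transversally along $F$ and identifies the normal bundle of $F$ with $E$.

\step{Step 3: a continuous solution.}
We claim that $E$ has a continuous semialgebraic section $s_1$ over $X\times\bar\Gamma$ which equals $s_0$ near $F$ and has no zero in $(X\times\bar D)\setminus F$.

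Consider closed $m$-manifolds mapped to $X\times\Gamma$, with a stable identification of the normal bundle with $E$. Since $TX$ is stably trivial and $E-T\Gamma=\xi-r$, this is the same as an identification of the stable normal bundle of the manifold with $\xi$. Moreover $\Gamma\simeq V\times\mathbb G$, and $\mathbb G\to BU$ is $(2r+1)$-connected. So the bordism group of these objects is $\MU_m(X\times V)$. By \eqref{cancel}, the class of $F$ comes from $X\times\{o\}$. Hence there is a bordism $B$ from $F$ to a manifold $F'$ mapping into $X\times(\Gamma\setminus D)$. By general position we may take $B$ embedded in $X\times\Gamma$.

A generic $t\in H^0(\bar\Gamma,E)$ has no zero on $\bar D$ or on the projection of $B$. As $\dim B<2N-2$, the stable normal structure of $B$ is represented by an isomorphism $\nu(B)\oplus\R\cong E$, and after a homotopy we may suppose that $t$ corresponds to $(0,1)$. Attach an outer collar to $B$. In a tubular neighbourhood replace $t$ by $(v,\chi)$, where $v$ is the normal coordinate and $\chi$ is a function which is negative inside $B$, positive on the collar, and vanishes transversally along $\partial B$. Near the frontier of the neighbourhood, deform $(v,\chi)$ back to $(0,1)$ without creating zeros.

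The only new zeros are $F$ and $F'$. The derivative along $F$ is homotopic, through isomorphisms, to that of $s_0$. A further change near $F$ therefore makes the section equal to $s_0$ there. Approximating it semialgebraically away from $F$ gives $s_1$.

\step{Step 4: comparison in homology.}
Let $\mathcal Q$ be the set of pairs $(x,s)$ with $x\in X$ and $s\in s_0(x)+H^0(\bar\Gamma,E\otimes I_{F_x}^2)$. It is a complex affine bundle over $X$. Let $d$ be its real dimension, and put $\varphi=s_1-s_0$.

An \emph{extra zero} of $(\tau,x,s)\in[0,2)\times\mathcal Q$ is a zero of $s+\tau\varphi(x,\cdot)$ in $\bar D\setminus F_x$. Extra zeros cannot accumulate at $F$, because $\varphi$ vanishes near $F$ and $s$ generates the ideal of $F_x$. So the set $\Sigma$ of triples having an extra zero is closed. Its complement $T$ is an oriented manifold with boundary $T_0=T\cap\{\tau=0\}$. By Step 3, $\sigma(x)=(1,x,s_0(x))$ is a mapping $X\to T$. We claim that
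\begin{equation}\label{homology}
H_i(T,T_0)=0\quad\text{for }i\leq m+1.
\end{equation}
The compactly supported cohomology of a product with $[0,2)$ vanishes. Lefschetz duality therefore gives
\[
H_i(T,T_0)\cong H_c^{d+1-i}(T)\cong H_c^{d-i}(\Sigma).
\]

For $k\leq m+2$, let $\Sigma_k$ be the space of triples together with $k$ distinct extra zeros $\gamma_1,\dots,\gamma_k$. By interpolation it is an affine bundle over the space of all $(\tau,x,\gamma_1,\dots,\gamma_k)$. Each zero imposes $2N$ real conditions and moves in at most $2N-2$ real dimensions, so $\dim\Sigma_k\leq d+1-2k$.

Let $\widetilde\Sigma$ be the space of triples in $\Sigma$ together with a probability measure supported on at most $m+1$ of their extra zeros. Recording such measures by their moments makes it a semialgebraic set, and the projection $\rho:\widetilde\Sigma\to\Sigma$ is proper. Filter $\widetilde\Sigma$ by the number of atoms. Each layer is an affine bundle over the space of $(\tau,x,\text{measure})$, so it is homeomorphic to a product with $[0,2)$. Therefore $H_c^*(\widetilde\Sigma)=0$.

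Over a triple with at most $m+1$ extra zeros, the fibre of $\rho$ is a simplex. The rest of $\widetilde\Sigma$ is an image of the product of $\Sigma_{m+2}$ with an $m$-simplex, so its dimension is at most $d-m-3$. By proper base change and a semialgebraic stratification, the cone of $\mathbb Z\to R\rho_*\mathbb Z$ has no compactly supported cohomology above degree $d-m-3$. Thus $H_c^k(\Sigma)=0$ for $k\geq d-m-1$, which proves \eqref{homology}.

\step{Step 5: the variety $W$.}
Let $W\subset\mathcal P$ consist of the pairs $(x,s)$, with $x\in X^\circ$, such that
\begin{enumerate}
\item[(a)] $s$ generates the ideal of $Z_x$ near $Z_x$;
\item[(b)] $s$ has at most one zero in $\bar D\setminus Z_x$, and such a zero lies in $\Gamma$ and is nondegenerate as a zero on $\Gamma$.
\end{enumerate}
Condition (a) is Zariski open. Where it holds, the zeros in $\bar D\setminus Z_x$ form a scheme $\Delta$ proper over the base, so (b) is open as well. Over $W$, the scheme $\Delta$ embeds as a closed subscheme of $W$. The nondegenerate zeros in $\Gamma\setminus Z_x$ form a variety \'etale over $W$ which contains $\Delta$. This variety maps to $\Gamma$, so it carries a framed bundle which is trivial off $\Delta$. Lemma \ref{glue} gives a framed bundle over $W$.

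We have $T_0\subset W$. For $(x,s)\in T_0$, the only possible zero in $\bar D\setminus Z_x$ is $f(x)$. So the restriction of our bundle to $T_0$ is topologically the pullback, under $T_0\to X$, of the framed bundle induced by $f$.

A point of $\mathcal Q\setminus W$ has two extra zeros, or an extra zero which is degenerate or outside $\Gamma$, or an extra zero while $f(x)\in D$. By interpolation, each of these conditions has real codimension at least $4$. Since $\mathcal Q\simeq X$ is simply connected, so is $\mathcal Q\cap W$. Also $T_0$ is connected, since its complement in $\mathcal Q$ has codimension at least $2$.

Attach discs to $T_0$ along generators of its fundamental group, obtaining a simply connected space $\widehat T_0$. The inclusion of $T_0$ extends to a mapping $\iota:\widehat T_0\to\mathcal Q\cap W$. Attach the same discs to $T$, and to $X$ along the projected loops. This gives spaces $\widehat T$ and $\widehat X$ with a projection $\widehat T\to\widehat X$, and $\widehat X$ is simply connected.

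By \eqref{homology} we have $H_1(\widehat T)=0$. So the plus construction $\widehat T^+$ is simply connected, has the homology of $\widehat T$, and still maps to $\widehat X$. By \eqref{homology} and Whitehead's theorem, $\widehat T_0\to\widehat T^+$ is $(m+1)$-connected. Hence $\sigma$ lifts up to homotopy to a mapping $\sigma_0:X\to\widehat T_0$, whose projection to $\widehat X$ is homotopic to the inclusion $X\subset\widehat X$.

Compose $\iota$ with the classifying mapping $W\to\Omega K$, or with the projection to $X$. On $T_0$ these composites are induced by $f$ and by $\mathrm{id}_X$ respectively. Up to homotopy they therefore factor through mappings on $\widehat X$ extending $f$ and $\mathrm{id}_X$. It follows that $\iota\circ\sigma_0:X\to W$ induces the class of $f$ and covers a mapping $X\to X$ homotopic to the identity.

That mapping can be approximated by regular ones, by Theorem \ref{BK}. The bundle $\mathcal P$ is a direct summand of a trivial one and $W$ is open in it. By the Stone--Weierstrass theorem, $\iota\circ\sigma_0$ is therefore homotopic to a regular mapping $X\to W$. Pull back the framed bundle and apply Lemma \ref{iwasawa}.
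\end{proof}

It remains to pass from $(\s^2)^j$ to $\s^{2j}$. We say that $\alpha\in\pi_{2j}(\Omega K)$ is \emph{realized} on a $2j$-dimensional product of spheres if $\alpha\circ c$ is homotopic to a regular family, where $c$ is a mapping of degree one onto $\s^{2j}$. Regular families can be inverted, so the orientation does not matter.

\begin{lem}\label{merge}
Let $a\geq2$, and let $P$ be a product of spheres or a point. If $\alpha$ is realized on $\s^a\times\s^2\times P$, then it is realized on $\s^{a+2}\times P$.
\end{lem}
\begin{proof}
Denote the points of $\s^a\times\s^2\times P$ by $(y,\eta,\zeta)$, with $\eta\in\C\cup\{\infty\}$. Choose $c$ so that it collapses the set $\{\eta=0\}$ to the base point. If the regular family $k$ is homotopic to $\alpha\circ c$, put
\[
h(y,\eta,\zeta)=k(y,0,\zeta)^{-1}k(y,\eta,\zeta).
\]
Normalizing the homotopy in the same way shows that $h$ is homotopic to $\alpha\circ c$ relative to $\{\eta=0\}$. For $\eta\in\C$ write
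\[
h=1+(\eta R_1+\bar\eta R_2)/Q .
\]
Here $Q$ is a real-valued polynomial in $y,\zeta,\eta,\bar\eta$ without zeros, and $R_1,R_2$ are polynomials in the same variables and $\lambda^{\pm1}$. Let $Q_0(y,\zeta)=Q|_{\eta=0}$.

Regard $\s^{a+2}$ as the unit sphere in $\R^{a+1}\times\C$, with coordinates $(x,w)$. Let $X'$ be its double cover given by $r^2=|x|^2$. Every complex point of this cover lying over a real point is real. For $\delta>0$, substitute
\[
y=\frac xr,\qquad \eta=\delta\,r^{2\nu}Q_0(y,\zeta)^2\,\frac{w}{1-r}.
\]
For $r\neq0$ this is a regular mapping into $\s^a\times\s^2\times P$; at $r=1$ one uses $w/(1-r)=(1+r)/\bar w$. If the integer $\nu$ is large, then $Q=Q_0(1+\delta ru)$, and $h$ becomes
\[
h'=1+\frac{\delta rU}{1+\delta ru},
\]
where $u$ and the coefficients of $U$ are polynomials in $x,w,\bar w,\zeta,r,\delta$ and $(1-r)^{-1}$. So $h'$ is a regular family on all of $X'\times P$. As $\delta\to0$, it tends to $1$ uniformly on $\{r\leq0\}$.

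Fix a small $\delta$. The framed bundle of $h'$ is defined over the preimage of some $(\s^{a+2}\times P)^\circ$. Let $\Delta$ be the locus where it is not trivial. By (F3), $\Delta$ has at most one point over each real point, and this point has $r>0$. After shrinking the base, the cover is \'etale along $\Delta$ and embeds $\Delta$. Lemma \ref{glue} yields a framed bundle whose class on $\s^{a+2}\times P$ is that of the continuous mapping $h'|_{r=|x|}$.

The substitution maps $\{r>0\}$ homeomorphically onto $\{\eta\neq0\}$. So this class is the composite of $\alpha$ with a mapping of degree $\pm1$. Lemma \ref{iwasawa} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loops}]
For $m=1$ the group is trivial. For odd $m\geq3$ apply Proposition \ref{product}. For $m=2j$ apply Proposition \ref{product} to $(\s^2)^j$, and then apply Lemma \ref{merge} $j-1$ times.
\end{proof}

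\section{Mappings into linear algebraic groups}\label{sec_groups}
Let $k$ be a regular family of loops on $\s^{n-1}$. In the variable $v$ given by $\lambda=(v-i)/(v+i)$, it has the form
\[
k_y(v)=1+\sum_{l=1}^c\Bigl(\frac{a_l(y)}{(v-i)^l}+\frac{b_l(y)}{(v+i)^l}\Bigr),
\]
and it takes values in $K$ for real $v$. We will transport it to a double cover of $\s^n$. To descend from there, we need a way of multiplying two loops which does not depend on their order.

Given $y\in\s^{n-1}$, $\sigma\in\R\setminus\{0\}$ and $\varepsilon>0$, put $(y_1,\sigma_1)=(y,\sigma)$ and $(y_2,\sigma_2)=(-y,-\sigma)$. For $j=1,2$ let
\[
v_j=\frac{u-\sigma_j}{\varepsilon},\qquad k_j(u)=k_{y_j}(v_j).
\]

\begin{lem}\label{symmetric}
There is a unique matrix function
\begin{equation}\label{kappa}
\kappa(u)=1+\sum_{j=1}^2\sum_{l=1}^c\Bigl(\frac{a_{jl}}{(v_j-i)^l}+\frac{b_{jl}}{(v_j+i)^l}\Bigr)
\end{equation}
such that $k_j^{-1}\kappa$ has no pole at $u=\sigma_j\pm i\varepsilon$, for $j=1,2$. It takes values in $K$ for real $u$, and it is unchanged when $(y,\sigma)$ is replaced by $(-y,-\sigma)$.

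The coefficients $a_{jl},b_{jl}$ are rational functions of $(y,\sigma,\varepsilon)$, with a common real denominator $Q$ which has no zero for $\sigma\neq0$, $\varepsilon\geq0$. For $\varepsilon=0$ they equal $a_l(y_j)$ and $b_l(y_j)$.
\end{lem}
\begin{proof}
Apply (F1), in the variable $v_2$, to the germ of $k_1^{-1}k_2$ at $v_2=i$. We obtain a polynomial loop $k'(v_2)$ such that, for $\kappa=k_1k'$, the function $k_2^{-1}\kappa$ is holomorphic and invertible at $v_2=i$. The same holds at $v_2=-i$, since all these functions are unitary on the real axis. Also $k_1^{-1}\kappa=k'$ is holomorphic and invertible at $v_1=\pm i$. Hence $\kappa$ has the form \eqref{kappa} and the required properties.

The conditions are linear in $a_{jl},b_{jl}$. Suppose that $\kappa'$, of the form \eqref{kappa} without the constant term, satisfies them. Then $\kappa^{-1}\kappa'$ has no poles and vanishes at $\infty$, so $\kappa'=0$. This gives uniqueness, and uniqueness gives the symmetry.

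Write the conditions at $\sigma_1\pm i\varepsilon$ as the vanishing of principal parts in the variable $v_1$, using
\[
(v_2\mp i)^{-l}=\varepsilon^l(2\sigma+\varepsilon v_1\mp i\varepsilon)^{-l}.
\]
Treat the other two points likewise. The resulting system $\mathsf Ma=b$ has coefficients which are regular for $\sigma\neq0$ and all real $\varepsilon$. For $\varepsilon=0$ it splits into two systems, whose unique solutions are the coefficients of $k_{y_1}$ and $k_{y_2}$. So $\mathsf M$ is injective for $\varepsilon\geq0$, and $a=(\mathsf M^*\mathsf M)^{-1}\mathsf M^*b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
After a translation, Observation \ref{reduction} reduces the problem to representing a class $\alpha\in\pi_n(K)$. We may assume $n\geq3$, since $\pi_2(K)=0$. By Theorem \ref{loops}, the corresponding class in $\pi_{n-1}(\Omega K)$ is represented by a regular family $k$. Apply Lemma \ref{symmetric} to it. Multiplying $Q$ by $Q(-y,-\sigma,\varepsilon)$, we make $Q$ invariant under $(y,\sigma)\mapsto(-y,-\sigma)$. Let $Q_0=Q|_{\varepsilon=0}$.

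Let $(x,t)\in\R^n\times\R$ be the coordinates on $\s^n$, and let $X'$ be the double cover given by $r^2=|x|^2$. Where $r\neq0$, define
\[
y=\frac xr,\qquad\sigma=\frac r{1+t}=\frac{1-t}r,\qquad\varepsilon=\delta\,r^{2\nu}Q_0(y,\sigma)^2,\qquad\Phi=\kappa(1),
\]
with $\delta>0$ and $\nu$ a large integer. Then $\Phi$ is a regular mapping from $X'\setminus\{r=0\}$ into $K$, invariant under $r\mapsto-r$. Explicitly,
\[
\Phi=1+\sum_{j,l}\varepsilon^l\Bigl(\frac{a_{jl}}{(1-\sigma_j-i\varepsilon)^l}+\frac{b_{jl}}{(1-\sigma_j+i\varepsilon)^l}\Bigr).
\]

We check that $\Phi$ is regular at the two points with $r=0$. For large $\nu$ the function $\varepsilon$ is a polynomial divisible by $\delta r$, and $Q=Q_0(1+\delta rU_0)$. Each of $\varepsilon a_{jl}$ and $\varepsilon b_{jl}$ has the form $\delta rU/(1+\delta rU_0)$. Here $U_0$ and $U$ are polynomials in $x,t,r,\delta$. At $t=1$ the function $\sigma$ is regular and vanishes, and at $t=-1$ the same is true of $1/\sigma$. Hence $(1-\sigma_j\pm i\varepsilon)^{-1}$ is regular at both points. So $\Phi$ extends regularly to $X'$, with value $1$ for $r=0$.

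Write $\Phi$ as a quotient of polynomials whose denominator $Q'(x,t,r)$ has no zero on $X'$. Multiply the numerator and the denominator by $Q'(x,t,-r)$. Both become even functions of $r$ on $X'$, hence polynomials in $x,t$. Thus $\Phi$ is a regular mapping $\s^n\to K$.

To find its class we use the sheet $r\geq0$. Let $\Psi=k_y((1-\sigma)/\varepsilon)$, extended by $1$ at the two poles. On a fixed small neighbourhood of the poles, both $\Phi$ and $\Psi$ tend to $1$ uniformly as $\delta\to0$. Off that neighbourhood, $a_{1l}$ and $b_{1l}$ tend uniformly to $a_l(y)$ and $b_l(y)$, the factors $(v_1\pm i)^{-l}$ are bounded by $1$, and $v_2=(1+\sigma)/\varepsilon$ tends uniformly to infinity. So $\Phi$ is homotopic to $\Psi$ for small $\delta$.

Along each meridian, $\sigma$ runs from $0$ to $\infty$ and $(1-\sigma)/\varepsilon$ runs from $+\infty$ to $-\infty$. Hence $\Psi$ represents $\pm\alpha$, and $\Phi$ or $\Phi^{-1}$ represents $\alpha$. The statement on density follows from Theorem \ref{BK}.
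\end{proof}

\section{Mappings into homogeneous spaces}\label{sec_hom}
Let $L\subset K$ be a closed connected subgroup, and let $B$ be the closed unit ball in $\R^{n-1}$. We need a relative form of Theorem \ref{loops}.

\begin{lem}\label{relative}
Every class in $\pi_n(K/L)=\pi_{n-1}(\Omega K,\Omega L)$ is represented by the restriction to $B$ of a regular family $k$ on $\R^{n-1}$ such that $k_x\in\Omega L$ for $x\in\partial B$.
\end{lem}
\begin{proof}
Let $\kappa:(B,\partial B)\to(\Omega K,\Omega L)$ represent the class. We may assume that $\kappa|_{\partial B}$ is a regular family of loops in $L$. For $n\geq3$ this follows from Theorem \ref{loops}, applied to the universal cover of the derived group of $L$. For $n=2$ it holds because every loop in $L$ is homotopic to a homomorphism. By (F1) we may also assume that $\kappa$ takes values in $\Omega_\pol K$.

As a mapping $B\times\s^1\to K_\C$, $\kappa$ is null-homotopic, so it is a product of mappings close to $1$. The Lie algebra of $K_\C$ has a basis of nilpotent elements $N_i$. Each factor can therefore be written as $\prod_i\exp(t_iN_i)$, with continuous functions $t_i$. Approximate the $t_i$ by polynomials in $x$ and $\lambda^{\pm1}$. We obtain $g\in K_\C(\C[x][\lambda^{\pm1}])$ such that $g^{-1}\kappa\cdot o$ lies in the big cell for all $x\in B$. By (F3), on $\partial B$ it equals $h\cdot o$, where $h\in K_\C(A(\partial B)[\mu])$, $\mu=\lambda^{-1}$ and $h|_{\mu=0}=1$.

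We extend $h$ to $\R^{n-1}$ by Quillen's patching argument. Let $e_1\neq e_2$ be points of $\partial B$. Projection from $e_i$ is a regular mapping $\R^{n-1}\setminus\{e_i\}\to\partial B$ which is the identity on $\partial B\setminus\{e_i\}$. Let $h_i$ be the pullback of $h$ under it. The coefficients of $h_i$ lie in $\C[x][1/\beta_i]$, for a real polynomial $\beta_i$ with no zero other than possibly $e_i$. Put
\[
s=\frac{\beta_1^{2\nu}}{\beta_1^{2\nu}+\beta_2^{2\nu}},\qquad\widetilde h(\mu)=\bigl(h_2(\mu)h_2(s\mu)^{-1}\bigr)\,h_1(s\mu).
\]
The first factor is congruent to $1$ modulo $1-s$, and the second modulo $s$. So for large $\nu$ both have coefficients regular on $\R^{n-1}$. On $\partial B$ we have $\widetilde h=h$.

The mapping $\gamma=g\widetilde h\cdot o$ from $\R^{n-1}$ to $\Gr$ is regular and equals $\kappa\cdot o$ on $\partial B$. Both $g^{-1}\gamma$ and $g^{-1}\kappa\cdot o$ map $B$ into the contractible big cell. Hence $\gamma|_B$ is homotopic to $\kappa\cdot o$ relative to $\partial B$. Lemma \ref{iwasawa} gives $k$.
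\end{proof}

\begin{proof}[Proof of Theorems \ref{twice} and \ref{complex}]
Take $K$ and $L$ from Observation \ref{reduction}. Let $\alpha\in\pi_n(K/L)$, and let $k$ be given by Lemma \ref{relative}. The algebra $\R[K]^L$ is finitely generated. For some $c$ and each generator $\psi$ we have
\[
\psi(k_x(\lambda))-\psi(1)=\sum_{|l|\leq c}\psi_l(x)\lambda^l,
\]
where the functions $\psi_l\in A(\R^{n-1})$ vanish on $\partial B$. They are therefore divisible by $q=1-|x|^2$.

Let $\theta$ be the Taylor polynomial of degree $c$ of $t^{-1/2}$ at $t=1$. Then $(1-t)^{c+1}$ divides $1-t\theta(t)^2$, and $0<\theta(t)\leq t^{-1/2}$ for $0<t\leq1$. So $x\mapsto\theta(|x|^2)x$ maps $B$ to itself and fixes $\partial B$ pointwise. Composing $k$ with this mapping changes neither its class nor $c$, and it makes every $\psi_l$ divisible by $q^{c+1}$.

Regard $\s^n$ as the unit sphere in $\R^{n-1}\times\C$, with coordinates $(x,z)$, so that $q=z\bar z$. The continuous mapping
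\[
(x,z)\mapsto k_x(z/|z|)L,
\]
extended by the base point for $z=0$, represents $\pm\alpha$. Hence
\[
(x,z)\mapsto k_x(z/\bar z)L
\]
represents $\pm2\alpha$. The functions $q^{c+1}(z/\bar z)^l$ with $|l|\leq c$ are polynomials, so this mapping is regular by Observation \ref{reduction}. Thus $2\pi_n(Y)\subset\pi_n^\alg(Y)$.

If $g:\s^n\to G$ and $f:\s^n\to Y$ are based and regular, then $g\cdot f$ is regular and represents the sum of $[f]$ and the image of $[g]$. Together with Theorem \ref{groups}, this gives the inclusion in Theorem \ref{twice}. Its last assertion follows from the homotopy sequence of $H\to G\to Y$.

Now let $G$ and $Y$ be complex. The homomorphism $K\to G$ extends to $K_\C$, and it induces a morphism to $Y$ from the affine variety $K_\C/L_\C$. The coordinate ring of this variety is generated by the same functions $\psi$. For $0\leq\tau\leq1$, the formula
\[
(x,z)\mapsto k_x(z/|z|^\tau)L_\C
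\]
defines a homotopy of mappings $\s^n\to K_\C/L_\C$. It is continuous at $z=0$ because the $\psi_l$ are divisible by $q^{c+1}$. For $\tau=1$ the mapping represents $\pm\alpha$. For $\tau=0$ it is regular, since each $q^{c+1}z^l$ with $|l|\leq c$ is a polynomial. As $\alpha$ was arbitrary, this proves Theorem \ref{complex}.
\end{proof}

\end{document}
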